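\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,url}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ptwo}{p_{2\to2}}
\allowdisplaybreaks

\begin{document}

\title{The triangle and the uniqueness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the uniqueness threshold of percolation equals the $\ell^2$
boundedness threshold on every Cayley graph of a group with an infinite
amenable normal subgroup. The main step is that, on any unimodular
transitive graph, the latter threshold is both the point where the triangle
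condition fails and the point where two independent clusters begin to have
infinite intersection.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be an infinite, connected, locally finite vertex-transitive graph,
fix a vertex $o$, and perform bond percolation on $G$ with parameter $p$.
Write $\CC(v)$ for the cluster of $v$, and put
\[
T_p(v,w)=\PP_p(v\lr w).
\]
We treat $T_p$ as an infinite matrix, so $T_p^k$ is a matrix power and
$\|T_p\|\in[1,\infty]$ is the operator norm on $\ell^2(G)$. The
\emph{triangle condition} of Aizenman and Newman \cite{AN84} is
$T_p^3(o,o)<\infty$. Since $T_p(v,v)=1$, it implies the \emph{bubble
condition}
\[
\beta(p):=T_p^2(o,o)=\sum_{x\in G}T_p(o,x)^2<\infty .
\]
Both hold when $T_p$ is bounded. Following Hutchcroft \cite{H19}, let
\[
\ptwo=\sup\{p:\|T_p\|<\infty\},
\]
and let $p_c$ and $p_u$ be the infima of the $p$ for which there is almost
surely an infinite cluster, respectively exactly one. Then
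\begin{equation}\label{eq:order}
p_c\le\ptwo\le p_u .
\end{equation}
Indeed, the rows of $T_p$ are summable when $p<p_c$ \cite{AB87,DT16}, while
a unique infinite cluster makes the entries of $T_p$ bounded below, by
Harris's inequality. See \cite{G99,LP16} for background, and \cite{H20a}
for the many consequences of $p<\ptwo$.

On amenable graphs the three thresholds coincide. A recent preprint
\cite{O26} shows that the first inequality in \eqref{eq:order} is strict on
every nonamenable transitive graph. Much less is known about the second.
It is strict on the $d$-regular tree, $d\ge3$, where
$\ptwo=(d-1)^{-1/2}$ and $p_u=1$. The first nonamenable examples of
equality, and the only ones we have found in the literature, are due to
Hutchcroft and Pan \cite{HP24a}: the product of a regular tree with an
infinite amenable Cayley graph, and the lamplighter graph over a tree.
Their proof relies on the tree, and leaves open the case of
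$H\times\mathbb{Z}$ for a general Cayley graph $H$. We show that no tree is
needed.

Recall that $G$ is \emph{unimodular} if it satisfies the mass transport
principle, that is, if $\sum_x\mu(o,x)=\sum_x\mu(x,o)$ for every
$\mu\ge0$ invariant under the automorphisms of $G$. All Cayley graphs are
unimodular.

\begin{thm}\label{thm:pu}
Let $G$ be a unimodular transitive graph. Suppose that $N$ is an infinite
amenable group of automorphisms which acts freely on the vertices, and whose
normalizer in $\operatorname{Aut}(G)$ is transitive. Then $p_u=\ptwo$.

In particular, $p_u=\ptwo$ on every Cayley graph of every finitely generated
group with an infinite amenable normal subgroup.
\end{thm}

This covers the product of any unimodular transitive graph with an infinite
amenable Cayley graph. It also covers, with any generating set, groups with
infinite center (such as the braid groups), lamplighter groups over arbitrary
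infinite groups, and $\mathbb{Z}^n\rtimes\mathrm{SL}_n(\mathbb{Z})$.

\begin{cor*}
In the setting of Theorem \ref{thm:pu}, for every $p<p_u$ the triangle
condition holds and $T_p(v,w)$ decays exponentially in the distance
$d(v,w)$. If $G$ is nonamenable, then at $p_u$ there is not a unique infinite
cluster.
\end{cor*}

Many cases of the last sentence were known \cite{S99,P00,GT16,HP24b}. For
instance, \cite{HP24b} covers amenable normal subgroups of exponential
growth.

The obstacle to Theorem \ref{thm:pu} is that $p>\ptwo$ is a statement about
an operator norm, and says nothing visible about clusters. Our second theorem
removes this obstacle, with no subgroup assumed. It is an analogue for
$\ptwo$ of the sharpness of the transition at $p_c$.

\begin{thm}\label{thm:sharp}
Let $G$ be a transitive graph.
\begin{enumerate}
\item[(i)] For $0<q<p<1$ we have
$\|T_q\|\le2^{14}\beta(p)/(p-q)^3$. Hence the bubble and triangle
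conditions hold for all $p<\ptwo$ and fail for all $p>\ptwo$.
\item[(ii)] If $G$ is unimodular and $p>\ptwo$, then with positive
probability the clusters of $o$ in two independent $p$-percolations have
infinite intersection.
\end{enumerate}
\end{thm}

For $p<\ptwo$ that intersection has finite mean $\beta(p)$, so the threshold
in (ii) is exact.

One lemma below uses a device from Kozma's note \cite{K09}. To handle the unbounded
operator $T_p$, he splits it according to the size of the cluster into
pieces which are bounded and positive (by an argument of \cite{AN84}), and
takes their square roots. In our range of $p$ the clusters may be infinite.
In Lemma \ref{lem:orth} we apply his decomposition to the \emph{intersections} of two
independent clusters, which are finite precisely in the case we need to rule
out. Other borrowed ideas are credited where they appear. We do not use
\cite{O26}.

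\section{The proof}

We begin with a heuristic. Take independent clusters of $v$ and $w$. They
have $T_p^2(v,w)$ common vertices on average. If they meet at all one might
expect about $\beta(p)$ common vertices, and one might also expect them to
meet with probability about $T_p(v,w)$. This suggests
$T_p^2\lesssim\beta(p)T_p$ entrywise, which for a symmetric matrix would give
$\|T_p\|\lesssim\beta(p)$. So above $\ptwo$ independent clusters should have
infinite intersection. On $H\times\mathbb{Z}$, shift one of them by $n$ in the
$\mathbb{Z}$ direction. They still come within distance $n$ of each other
infinitely often, so a small increase of $p$ joins them. Thus connection
probabilities do not decay along $\mathbb{Z}$, which forces uniqueness.

There are two gaps here. First, the inequality $T_p^2\lesssim\beta(p)T_p$
is false: on a tree, $T_p^2(v,w)\ge d(v,w)T_p(v,w)$. The error comes from
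pivotal edges, and we will pay for them by raising $p$. Second, an infinite
mean does not make the intersection infinite. For this we will use positivity
to show that a finite intersection has a polynomial tail, and then improve
the polynomial tail to a finite mean.

We now turn to the rigorous argument. We use the Harris and BK inequalities
and Russo's formula \cite{G99}, and the fact that the union of independent
$q$- and $\eta$-percolations is a percolation with parameter at most
$q+\eta$. For an edge $e$, let $\omega^e$ and $\omega_e$ be the configuration
$\omega$ with $e$ made open, respectively closed. Given $0<q<p<1$, write
\begin{equation}\label{eq:qj}
\delta=p-q,\qquad q_j=p-2^{-j}\delta,\qquad
\delta_j=q_{j+1}-q_j=p-q_{j+1}=2^{-j-1}\delta .
\end{equation}
We will iterate along the $q_j$ using the following fact.

\begin{lem}\label{lem:iterate}
Let $\alpha>1$ and $K,L>0$. If a bounded sequence $a_j\ge0$ satisfies
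$a_j^\alpha\le KL^ja_{j+1}$ for all $j\ge0$, then
$a_0\le K^{1/(\alpha-1)}L^{1/(\alpha-1)^2}$.
\end{lem}

\begin{proof}
By induction $a_0\le a_k^{\alpha^{-k}}\prod_{j<k}(KL^j)^{\alpha^{-j-1}}$.
Let $k\to\infty$.
\end{proof}

\begin{defn*}
Let $\CC(v)$ and $\CC'(v)$ be the clusters of $v$ in two independent
percolations with the same parameter, and let $\II(v)=\CC(v)\cap\CC'(v)$.
The sets $\II(v)$ partition the vertices, and we call them \emph{classes}.
Given a finite nonempty set of vertices $A$, put
\[
F_p(v,w)=\sum_{x\in A}T_p(v,x)T_p(w,x),\qquad M_p=\sup_uF_p(u,u).
\]
\end{defn*}

Since $F_p$ is a Gram matrix, Cauchy--Schwarz gives
\begin{equation}\label{eq:gram}
F_p(v,w)\le M_p\le\min\{|A|,\beta(p)\}.
\end{equation}
The next lemma is a second moment estimate. The decomposition at the last
pivotal edge in its proof is that of Aizenman and Barsky \cite{AB87}.

\begin{lem}\label{lem:second}
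For $0<q<p<1$ and all vertices $v,w$,
\[
\PP_p\Big(|\CC(v)\cap\CC'(w)\cap A|\ge\tfrac12F_q(v,w)\Big)
\ge\frac{\delta^2F_q(v,w)^2}{4M_pF_p(v,w)} .
\]
\end{lem}

\begin{proof}
Work in a finite connected subgraph $H$ containing $A$, $v$ and $w$, and mark
quantities computed in $H$ by a superscript. For $s\in(0,1)$ define
\[
W_s(v,u,x)=\one_{\{u=v\}}T^H_s(v,x)+s\sum_{e=\{u',u\}}
\PP^H_s(v\lr u',\ u\lr x\text{ and }v\not\lr u\text{ in }\omega_e),
\]
the sum being over the edges of $H$ at $u$. By Russo's formula,
\begin{equation}\label{eq:Wsum}
\sum_uW_s(v,u,x)=\frac{d}{ds}\big(sT^H_s(v,x)\big).
\end{equation}
We claim that
\begin{equation}\label{eq:three}
\PP^H_s(v\lr x,\ v\lr y)\le\sum_uW_s(v,u,x)\,T_s(u,y).
\end{equation}

Suppose $v\lr x$ and $v\lr y$. By Menger's theorem there are two
possibilities. The first is that there are edge-disjoint open paths from $v$
to $x$ and from $v$ to $y$. By BK, this is accounted for by the first term of
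$W_s$. The second is that closing some open edge $e$ separates $v$ from both
$x$ and $y$. Choose $e=\{u',u\}$ so that the cluster $D$ of $v$ in $\omega_e$
is maximal, with $u'\in D$ and $u\notin D$. By maximality and Menger's theorem,
there are edge-disjoint open paths in $H\setminus D$ from $u$ to $x$ and from
$u$ to $y$. Now fix $e$ and condition on $D$. The edge $e$ and the edges of
$H\setminus D$ are still independent, so by BK the conditional probability that
$e$ is open and such paths exist is at most
$s\,T_s^{H\setminus D}(u,x)\,T_s(u,y)$. Averaging over $D$ and summing over $e$
gives the second term of $W_s$, and proves \eqref{eq:three}.

Now let the two percolations on $H$ have \emph{random} parameters,
independent and uniform on $[q,p]$, and let
$Z=|\CC(v)\cap\CC'(w)\cap A|$. Then $\EE Z\ge F^H_q(v,w)$. Let $\overline W$
be the average of $W_s$ over $s\in[q,p]$. By \eqref{eq:Wsum} we have
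$\sum_u\overline W(v,u,x)\le T_p(v,x)/\delta$. Hence, by \eqref{eq:three} and
\eqref{eq:gram},
\begin{align*}
\EE Z^2&=\sum_{x,y\in A}\PP\big(x,y\in\CC(v)\big)\,\PP\big(x,y\in\CC'(w)\big)\\
&\le\sum_{x\in A}\sum_{u,u'}\overline W(v,u,x)\,\overline W(w,u',x)\,F_p(u,u')
\le\delta^{-2}M_pF_p(v,w).
\end{align*}
The Paley--Zygmund inequality gives
\[
\PP\big(Z\ge\tfrac12F_q^H(v,w)\big)\ge
\frac{\delta^2F^H_q(v,w)^2}{4M_pF_p(v,w)} .
\]
The left side only grows if we replace $Z$ by the same count for two
$p$-percolations on $G$. Do so, and let $H\uparrow G$.
\end{proof}

\begin{lem}\label{lem:glue}
For $0<q<p<1$ we have
$\PP_q(\CC(v)\cap\CC'(w)\ne\emptyset)\le T_p(v,w)/\delta$.
\end{lem}

\begin{proof}
It suffices to prove this in a finite subgraph. Let $\omega,\omega'$ be the two
configurations. Let $\tilde\omega$ agree with $\omega$ on the edges touching
$\CC(v)$ and with $\omega'$ on the others. Conditioning on $\CC(v)$ shows that
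$\tilde\omega$ is a $q$-percolation. If the two clusters meet, follow an
$\omega'$-open path from $w$ until it first reaches $\CC(v)$. All its edges,
except perhaps the last, are open in $\tilde\omega$. So $v$ and $w$ can be joined
in $\tilde\omega$ by opening at most one edge, and an independent
$\delta$-percolation contains that edge with probability $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
We may assume $\beta=\beta(p)<\infty$. Fix $v$, $w$ and $A$, and put
$a_j=F_{q_j}(v,w)$, with $q_j$ as in \eqref{eq:qj}. Apply Lemma \ref{lem:second}
to the pair $(q_j,q_{j+1})$ and Lemma \ref{lem:glue} to the pair $(q_{j+1},p)$.
Together with \eqref{eq:gram} they give
\[
a_j^2\le4\beta\delta_j^{-3}T_p(v,w)\,a_{j+1}
=32\beta\delta^{-3}T_p(v,w)\,8^ja_{j+1}.
\]
Lemma \ref{lem:iterate} yields $a_0\le2^8\beta\delta^{-3}T_p(v,w)$. Letting $A$
exhaust $G$, we get the entrywise inequality
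\begin{equation}\label{eq:reverse}
T_q^2\le2^8\beta(p)(p-q)^{-3}\,T_p .
\end{equation}
This is the correct form of the heuristic. It is a percolation counterpart of the
bubble inequality for self-avoiding walk \cite[\S1.5]{MS93}.

Apply \eqref{eq:reverse} to $(q_j,q_{j+1})$. It gives
$T_{q_j}^2\le c_jT_{q_{j+1}}$ with $c_j=2^8\beta\delta_j^{-3}$. Since
$c_{j+1}=8c_j$, the matrices $X_j=T_{q_j}/(8c_j)$ satisfy $X_j^2\le X_{j+1}$
entrywise. Thus every entry of $X_0^{2^k}$ is at most the corresponding entry of
$X_k$, which is at most $1$. Let $Y$ be an $n\times n$ principal submatrix of
$X_0$. It is symmetric with nonnegative entries, so by the spectral theorem
\[
\|Y\|^{2^k}=\|Y^{2^k}\|\le n\qquad\text{for all }k .
\]
Hence $\|Y\|\le1$ for every such $Y$, and so $\|X_0\|\le1$. In other words,
$\|T_q\|\le8c_0=2^{14}\beta\delta^{-3}$.
\end{proof}

For part (ii), let $P$ be the transition matrix of simple random walk on $G$, and
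let $\rho=\|P\|$. Recall that $\rho<1$ when $G$ is nonamenable
\cite[Chapter 6]{LP16}. The next lemma is where we use the decomposition of
\cite{K09}. It is a version for classes of a lemma of Schramm on critical
clusters, see \cite{K11}.

\begin{lem}\label{lem:orth}
Let $G$ be unimodular, and suppose that $\II(o)$ is finite $\PP_p$-almost surely.
Then for every integer $r\ge0$,
\[
\sum_wP^r(o,w)\,T_p(o,w)^2\le\rho^r .
\]
\end{lem}

\begin{proof}
Put $B_n(v,w)=\PP_p(w\in\II(v),\ |\II(v)|=n)$. The classes are finite, so
$T_p(v,w)^2=\sum_nB_n(v,w)$. Each $B_n$ is symmetric with row sums at most $n$,
hence bounded on $\ell^2(G)$. It is also positive, because for real, finitely
supported $f$,
\[
\langle B_nf,f\rangle=\EE_p\sum_{I}\Big(\sum_{v\in I}f(v)\Big)^2\ge0,
\]
where $I$ runs over the classes of size $n$. Let $S_n=\sqrt{B_n}$. This operator
commutes with the automorphisms of $G$ because $B_n$ does.

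If $X$ and $Y$ are bounded operators commuting with the automorphisms, then
$(XY)(o,o)=(YX)(o,o)$. This is the mass transport principle applied to the positive
and negative parts of $X(v,w)Y(w,v)$, which is absolutely summable in each variable
by Cauchy--Schwarz. Taking $X=P^rS_n$ and $Y=S_n$ gives
\[
(P^rB_n)(o,o)=\langle P^rS_n\one_o,S_n\one_o\rangle
\le\rho^r\|S_n\one_o\|^2=\rho^r\,\PP_p(|\II(o)|=n).
\]
Now sum over $n$.
\end{proof}

We will twice need an integrated form of Russo's formula. If $X$ is a decreasing
measurable function of countably many independent edges, with values in $[0,a]$,
then
\begin{equation}\label{eq:russo}
\int_0^1\sum_e\EE_s\big[X(\omega_e)-X(\omega^e)\big]\,ds\le a .
\end{equation}
Indeed, $s\mapsto\EE_sX$ is decreasing, hence differentiable almost everywhere.
Raising the parameter on a finite set of edges only, we see that
$-\frac{d}{ds}\EE_sX$ is at least the sum over that set.

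The following argument counts mergers of large classes, in the spirit of
\cite{AKN87}. Combining such a count with the decay of connection probabilities to
get a tail bound is an idea of Hutchcroft \cite{H20b}, who applied it to critical
clusters.

\begin{lem}\label{lem:tail}
Let $G$ be unimodular and nonamenable, and let $0<q<p<1$. If $\II(o)$ is finite
$\PP_p$-almost surely, then there are $C,c>0$ such that
$\PP_q(|\II(o)|\ge m)\le Cm^{-c}$ for all real $m>0$.
\end{lem}

\begin{proof}
We may take $m\ge1$. View the pair of configurations as a single configuration $\xi$
on two copies of the edge set. Call a class \emph{large} if it has at least $m$
vertices. Let $f_x=1/\max\{|\II(x)|,m\}$, a decreasing function of $\xi$ with values
in $[0,1/m]$, and define
\[
J(s)=\sum_e\EE_s\big[f_o(\xi_e)-f_o(\xi^e)\big],\qquad
D_e=\sum_x\big(f_x(\xi_e)-f_x(\xi^e)\big).
\]
By \eqref{eq:russo}, $\int_0^1J(s)\,ds\le1/m$. Apply the mass transport principle to
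$\mu(x,y)=\sum_{e\ni y}\EE_s[f_x(\xi_e)-f_x(\xi^e)]$. It gives
$\sum_{e\ni y}\EE_sD_e=2J(s)$ for every vertex $y$, so
\begin{equation}\label{eq:De}
\EE_sD_e\le2J(s)\qquad\text{for every }e .
\end{equation}
The sum of $f_x$ over any class is at most $1$, and it equals $1$ for a finite large
class. All terms of $D_e$ are nonnegative. Therefore $D_e\ge1$ whenever opening $e$
merges two finite large classes.

By Lemma \ref{lem:orth}, for every $r$ there is a vertex $w$ with $d(o,w)\le r$ and
$T_p(o,w)^2\le\rho^r$. Let $s\in[q,p]$, and let $\mathcal{E}$ be the event that $o$
and $w$ lie in distinct large classes. Harris's inequality gives
\begin{equation}\label{eq:harris}
\PP_q(|\II(o)|\ge m)^2\le\PP_s(\II(o)\text{ and }\II(w)\text{ are large})
\le\rho^r+\PP_s(\mathcal{E}).
\end{equation}

List the two copies of the edges of a geodesic from $o$ to $w$ as
$e_1,\dots,e_\ell$, where $\ell\le2r$. Let $\xi^{(i)}$ be $\xi$ with $e_1,\dots,e_i$
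made open. The law of $\xi^{(i)}$ is at most $q^{-2r}$ times the law of $\xi$. In
particular its classes are almost surely finite. On $\mathcal{E}$ there is a first $i$
for which $o$ and $w$ lie in one class of $\xi^{(i)}$, and then
$D_{e_i}(\xi^{(i-1)})\ge1$. By \eqref{eq:De} it follows that
$\PP_s(\mathcal{E})\le4rq^{-2r}J(s)$. Insert this in \eqref{eq:harris} and average over
$s\in[q,p]$ to get
\[
\PP_q(|\II(o)|\ge m)^2\le\rho^r+\frac{4rq^{-2r}}{(p-q)m}.
\]
Finally, take $r=\lfloor\log m/(4\log(1/q))\rfloor$, so that $q^{-2r}\le\sqrt m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Suppose that $\II(o)$ is almost surely finite at some parameter $p_0>0$. Then $p_0<1$,
and we must show that $p_0\le\ptwo$.

Let $G$ first be amenable. For $p>p_c$ the infinite cluster is unique
\cite[Chapter 7]{LP16}, so $\PP_p(x\in\II(o))=T_p(o,x)^2$ is bounded below in $x$. By
Fatou's lemma $\II(o)$ is then infinite with positive probability. Hence
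$p_0\le p_c\le\ptwo$.

Now let $G$ be nonamenable, and fix $0<q<p<p_0$. By Lemma \ref{lem:tail} there are
$C,c>0$ with $\PP_s(|\II(o)|\ge m)\le Cm^{-c}$ for all $s\le p$ and $m>0$. Fix a finite
set $A$ and put $a_j=M_{q_j}$, with $q_j$ as in \eqref{eq:qj}. Apply Lemma
\ref{lem:second} to $(q_j,q_{j+1})$ with $v=w=u$. We obtain
\[
\frac{\delta_j^2\,F_{q_j}(u,u)^2}{4a_{j+1}^2}
\le\PP_{q_{j+1}}\big(|\II(u)|\ge\tfrac12F_{q_j}(u,u)\big)
\le2^cC\,F_{q_j}(u,u)^{-c}.
\]
Rearranging and taking the supremum over $u$ gives
\[
a_j^{1+c/2}\le K\,2^ja_{j+1},
\]
where $K$ depends only on $C$, $c$ and $\delta$. The sequence $a_j$ is bounded by $|A|$,
so Lemma \ref{lem:iterate} bounds $a_0$ by a constant \emph{independent of $A$}. Thus
$\beta(q)<\infty$, and $q\le\ptwo$ by part (i). Let $q\uparrow p_0$.
\end{proof}

It remains to prove Theorem \ref{thm:pu}. From here on $G$ and $N$ are as in that
theorem, and $Nv$ denotes the orbit of $v$. For each vertex $v$ there is an automorphism
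$\varphi$ normalizing $N$ with $\varphi(o)=v$. Since $\varphi(No)=Nv$ and
$d(v,zv)=d(o,\varphi^{-1}z\varphi(o))$, neither the law of $|\CC(v)\cap Nv|$ nor the number
\[
k(R)=|\{z\in N:d(v,zv)\le R\}|
\]
depends on $v$. Moreover $k(R)$ is finite and tends to infinity with $R$.

The next lemma is the shifting step of the heuristic. When $N$ is not central the shift
depends on the location, as in the classical use of conjugates to bound the growth of a
normal subgroup from below.

\begin{lem}\label{lem:shift}
Let $0<q<p<1$. If $\PP_q(|\II(o)|=\infty)>0$, then $\sum_{z\in N}T_p(o,zo)=\infty$.
\end{lem}

\begin{proof}
Put $\eta=(p-q)/2$, fix an integer $R\ge1$, and let $L=\lceil\eta^{-R}\rceil$. Let
$\omega,\omega'$ be the two $q$-percolations, and let $\omega''$ be an independent
$\eta$-percolation. When $\II(o)$ is infinite, use a fixed enumeration of the vertices to
choose $y_1,\dots,y_L\in\II(o)$ at mutual distances greater than $2R$, and put
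\[
n_z=|\{i:d(y_i,zy_i)\le R\}|\le L\qquad(z\in N).
\]
Then $\sum_zn_z=Lk(R)$. When $\II(o)$ is finite, put $n_z=0$.

Fix $z$ and condition on $\omega,\omega'$. For each $i$ counted by $n_z$, take a geodesic
from $y_i$ to $zy_i$. These geodesics are disjoint, and each is open in $\omega''$ with
probability at least $1/L$. So at least one is open with probability at least
\[
1-e^{-n_z/L}\ge\frac{n_z}{2L}.
\]
If the $i$th is open, then $zy_i$ lies both in the cluster of $o$ in $\omega\cup\omega''$
and in the cluster of $zo$ in the translated configuration $z\omega'$. These two
configurations are independent percolations with parameters at most $p-\eta$. Lemma
\ref{lem:glue} therefore gives $T_p(o,zo)\ge\eta\,\EE[n_z]/(2L)$. Summing over $z$,
\[
\sum_{z\in N}T_p(o,zo)\ge\tfrac12\eta\,k(R)\,\PP_q(|\II(o)|=\infty).
\]
Let $R\to\infty$.
\end{proof}

The last two lemmas are forms of the relative sharpness and relative Burton--Keane theorems
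of Hutchcroft and Pan \cite{HP24b}. We include short proofs in our setting. The first uses
the comparison method of Vanneuville \cite{V23}.

\begin{lem}\label{lem:relsharp}
Let $0<q<p<1$. If $\CC(o)\cap No$ is finite $\PP_p$-almost surely, then
$\sum_{z\in N}T_q(o,zo)<\infty$.
\end{lem}

\begin{proof}
Let $\epsilon=\min\{\frac12,1-q/p\}$, and choose $m\ge1$ with
$\PP_p(|\CC(o)\cap No|>m)\le\epsilon/2$. For every vertex $v$, translating by $z^{-1}$ gives
\[
\sum_{z\in N}\PP_p\big(v\lr zo,\ |\CC(v)\cap Nv|\le m\big)
=\sum_{z\in N}\PP_p\big(z^{-1}v\lr o,\ |\CC(o)\cap Nv|\le m\big)\le m .
\]
Mark each vertex of $No$ independently with probability $h=\epsilon/(2m)$. Then for every $v$,
\begin{equation}\label{eq:mark}
\PP_p(\CC(v)\text{ contains a mark})\le\PP_p(|\CC(v)\cap Nv|>m)+hm\le\epsilon .
\end{equation}

Restrict to a finite subgraph $H$ containing $o$, where \eqref{eq:mark} still holds. Let
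$\mathcal{U}$ be the event that $\CC(o)$ contains no mark. Explore $\CC(o)$ without looking at
the marks: at each step test an untested edge $e$ from the set $S$ found so far to a vertex
$y\notin S$. Let $\mathcal{F}$ be the history before this step, and let $\mathcal{Y}$ be the
event that the cluster of $y$ in $H\setminus S$ contains no mark. If $\mathcal{U}$ holds with
$e$ closed and $\mathcal{Y}$ holds, then $\mathcal{U}$ holds with $e$ open. Both events are
decreasing in the untested edges and the marks, so Harris's inequality and \eqref{eq:mark} give
\[
\PP_p(\mathcal{U}\mid\mathcal{F},\ e\text{ open})
\ge(1-\epsilon)\,\PP_p(\mathcal{U}\mid\mathcal{F},\ e\text{ closed})
\ge(1-\epsilon)\,\PP_p(\mathcal{U}\mid\mathcal{F}).
\]
By Bayes' rule, $\PP_p(e\text{ open}\mid\mathcal{F},\mathcal{U})\ge p(1-\epsilon)\ge q$. Coupling
edge by edge, we see that $\CC(o)$ under $\PP_p(\,\cdot\mid\mathcal{U})$ stochastically contains
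$\CC(o)$ under $\PP_q$. With $Y=|\CC(o)\cap No|$, computed in $H$, this gives
\[
\EE_qY\le\frac{\EE_p[Y(1-h)^Y]}{\PP_p(\mathcal{U})}\le2\sup_{t\ge0}te^{-ht}\le\frac1h .
\]
Let $H\uparrow G$.
\end{proof}

\begin{lem}\label{lem:relunique}
If $0<q<1$ and $\theta:=\PP_q(|\CC(o)\cap No|=\infty)>0$, then $p_u\le q$.
\end{lem}

\begin{proof}
Call a cluster \emph{heavy} if it has infinite intersection with $No$. We first show that for
almost every $s\in(0,1)$ there is $\PP_s$-almost surely at most one heavy cluster.

Fix an edge $e$, an integer $m$ and a finite set $W\subset N$. Let $\pi_s$ be the probability that
in $\omega_e$ the ends of $e$ lie in distinct clusters, each containing at least $m$ vertices of
$Wo$. Since $N$ is amenable, there is a finite nonempty $\Lambda\subset N$ such that
$zW\subset\Lambda$ for at least half of the $z\in\Lambda$. Consider
\[
X=\sum_{\text{clusters }\CC}\min\{1,|\CC\cap\Lambda o|/m\}.
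\]
This function is decreasing and takes values in $[0,|\Lambda|/m]$. If $zW\subset\Lambda$, then
opening the edge $ze$ lowers $X$ by $1$ with probability at least $\pi_s$. An edge equals $ze$ for
at most two elements $z$, so \eqref{eq:russo} gives $\int_0^1\pi_s\,ds\le4/m$. Let $W\uparrow N$
and then $m\to\infty$. We find that for almost every $s$, almost surely no edge $e$ joins two
distinct heavy clusters of $\omega_e$.

Fix such an $s$, and suppose that two given vertices lie in distinct heavy clusters with positive
probability. Open the edges of a fixed path between them one at a time. The edge that first connects
them joins two distinct heavy clusters. Each intermediate configuration has a law absolutely
continuous with respect to $\PP_s$, so this is a contradiction.

Now choose such an $s$ with $s>q$, and let $v$ be any vertex. With probability $\theta$ the
$q$-cluster of $v$ contains $zv$ for infinitely many $z\in N$. Fix a path $\gamma$ from $v$ to $o$.
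Infinitely many of the corresponding paths $z\gamma$ are pairwise disjoint, and an independent
$(s-q)$-percolation opens infinitely many of these. Hence $\PP_s(\CC(v)\text{ is heavy})\ge\theta$.
By Harris's inequality and the uniqueness of the heavy cluster, $T_s(v,w)\ge\theta^2$ for all $v,w$.

Lyons and Schramm \cite[Theorem 4.1]{LS99} proved that on a unimodular transitive graph,
$\inf_{v,w}T_s(v,w)=0$ whenever there is more than one infinite cluster almost surely. So the
infinite cluster at $s$ is unique, and $p_u\le s$. Let $s\downarrow q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pu}]
By \eqref{eq:order} we may assume $\ptwo<1$, and it suffices to prove $p_u\le\ptwo$. Take
$\ptwo<p_1<p_2<p_3<1$. By Theorem \ref{thm:sharp}(ii), $\II(o)$ is infinite with positive
probability at $p_1$. By Lemma \ref{lem:shift}, $\sum_zT_{p_2}(o,zo)=\infty$. By Lemma
\ref{lem:relsharp}, $\CC(o)\cap No$ is infinite with positive probability at $p_3$. By Lemma
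\ref{lem:relunique}, $p_u\le p_3$. Let $p_3\downarrow\ptwo$.

For a Cayley graph, the group acts freely and transitively by left multiplication and normalizes
each of its normal subgroups, so the hypotheses hold.
\end{proof}

\begin{proof}[Proof of the corollary]
For $p<p_u=\ptwo$ we have $T_p^3(o,o)\le\|T_p\|^3<\infty$. Exponential decay of $T_p(v,w)$ in
$d(v,w)$ holds on any transitive graph when $p<\ptwo$, by \cite[Theorem 2.2]{H20a}. Finally,
$\beta(p)<\infty$ for $p<p_u$, so Lemma \ref{lem:orth} applies there. Each $T_p(o,w)$ is an
increasing limit of increasing polynomials in $p$, hence left continuous, so the inequality of that
lemma also holds at $p_u$. If $\rho<1$ this gives $\inf_wT_{p_u}(o,w)=0$, which rules out a unique
infinite cluster.
\end{proof}

\noindent\emph{Closing remark.} One cannot take $q=p$ in Theorem \ref{thm:sharp}(i): on
$\mathbb{Z}^d$ with $d$ large the triangle condition holds at $p_c$ \cite{HS90}, while
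$\|T_{p_c}\|=\sum_xT_{p_c}(o,x)=\infty$. Amenability of $N$ was used only in Lemma
\ref{lem:relunique}. Thus on any Cayley graph and for any $p>\ptwo$, the cluster of the identity has
infinite intersection with any given infinite normal subgroup with positive probability. We do not
know whether unimodularity can be dropped from Theorem \ref{thm:sharp}(ii).

\begin{thebibliography}{AKN87}

\bibitem[AB87]{AB87} M. Aizenman and D. J. Barsky, Sharpness of the phase transition in percolation
models. \emph{Comm. Math. Phys.} 108 (1987), 489--526.

\bibitem[AKN87]{AKN87} M. Aizenman, H. Kesten and C. M. Newman, Uniqueness of the infinite cluster and
continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.}
111 (1987), 505--531.

\bibitem[AN84]{AN84} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in
percolation models. \emph{J. Statist. Phys.} 36 (1984), 107--143.

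\bibitem[DT16]{DT16} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase
transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016),
725--745.

\bibitem[GT16]{GT16} D. Gaboriau and R. Tucker-Drob, Approximations of standard equivalence relations
and Bernoulli percolation at $p_u$. \emph{C. R. Math. Acad. Sci. Paris} 354 (2016).

\bibitem[G99]{G99} G. Grimmett, \emph{Percolation}, second edition. Springer, 1999.

\bibitem[HS90]{HS90} T. Hara and G. Slade, Mean-field critical behaviour for percolation in high
dimensions. \emph{Comm. Math. Phys.} 128 (1990), 333--391.

\bibitem[H19]{H19} T. Hutchcroft, Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29
(2019). arXiv:1804.10191.

\bibitem[H20a]{H20a} T. Hutchcroft, The $L^2$ boundedness condition in nonamenable percolation.
\emph{Electron. J. Probab.} 25 (2020). arXiv:1904.05804.

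\bibitem[H20b]{H20b} T. Hutchcroft, Locality of the critical probability for transitive graphs of
exponential growth. \emph{Ann. Probab.} 48 (2020).

\bibitem[HP24a]{HP24a} T. Hutchcroft and M. Pan, Dimension jump at the uniqueness phase transition for
percolation in $T\times\mathbb{Z}^d$. Preprint, 2024.

\bibitem[HP24b]{HP24b} T. Hutchcroft and M. Pan, Percolation at the uniqueness threshold via subgroup
relativization. Preprint, 2024.

\bibitem[K09]{K09} G. Kozma, The triangle and the open triangle. arXiv:0907.1959.

\bibitem[K11]{K11} G. Kozma, Percolation on a product of two trees. \emph{Ann. Probab.} 39 (2011).
arXiv:1003.5240.

\bibitem[LP16]{LP16} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}. Cambridge
University Press, 2016.

\bibitem[LS99]{LS99} R. Lyons and O. Schramm, Indistinguishability of percolation clusters.
\emph{Ann. Probab.} 27 (1999), 1809--1836.

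\bibitem[MS93]{MS93} N. Madras and G. Slade, \emph{The Self-Avoiding Walk}. Birkh\"auser, 1993.

\bibitem[O26]{O26} OpenAI, Nonuniqueness of percolation on nonamenable quasi-transitive graphs.
Preprint, September 2026, \url{github.com/openai/math}.

\bibitem[P00]{P00} Y. Peres, Percolation on nonamenable products at the uniqueness threshold.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36 (2000), 395--406.

\bibitem[S99]{S99} R. H. Schonmann, Percolation in $\infty+1$ dimensions at the uniqueness threshold.
In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.

\bibitem[V23]{V23} H. Vanneuville, Exponential decay of the volume for Bernoulli percolation via
stochastic comparison. Preprint, 2023.

\end{thebibliography}

\end{document}
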